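\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{main:main}{Theorem~\ref{thrm:main}}
\newtheorem*{main:embed}{Theorem~\ref{thrm:embed}}
\newtheorem*{main:simple}{Theorem~\ref{thrm:simple}}
\newtheorem*{main:nf}{Theorem~\ref{thrm:nf}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Nuc}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EG}{\mathrm{EG}}
\newcommand{\SG}{\mathrm{SG}}
\newcommand{\AG}{\mathrm{AG}}
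\newcommand{\NF}{\mathrm{NF}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\FSym}{FSym}

\numberwithin{equation}{section}

\begin{document}

\title[Non-elementary amenable groups of type $\F_n$]{Non-elementary amenable groups of type $\F_n$, and exotic groups of type $\F_\infty$ without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n$ there is an amenable group of type $\F_n$ that is not elementary amenable. Such groups were known for $n\le 2$, by work of Grigorchuk. More precisely, we embed every contracting self-similar group in a group of type $\F_n$ that is built from it by elementary operations. The overgroup is an ascending HNN extension of a wreath product with a Houghton group, and the proof locates an attractor with finite $n$-skeleton inside its classifying space. As a first application, we construct amenable groups of type $\F_n$ containing an infinite finitely generated simple group. As a second, we use the Lodha--Moore groups to embed every contracting group, for instance Grigorchuk's infinite $2$-group, in a non-amenable group of type $\F_\infty$ without non-abelian free subgroups.
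\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

Write $\EG$ for the class of elementary amenable groups, $\AG$ for the class of amenable groups, and $\NF$ for the class of groups without non-abelian free subgroups. Then
\[
\EG\subseteq\AG\subseteq\NF,
\]
and the von Neumann--Day problem \cite{day57} asked whether these inclusions are equalities. Ol'shanskii \cite{olshanskii80} showed that the second is strict, and Grigorchuk \cite{grigorchuk84} that the first is. The problem has since been revisited under stronger and stronger finiteness conditions. Here type $\F_n$ means having a $K(\pi,1)$ with finitely many cells in dimensions up to $n$, so $\F_2$ is finite presentability, and type $\F_\infty$ means type $\F_n$ for every $n$.

For the second inclusion there are now counterexamples in all dimensions. Ol'shanskii and Sapir \cite{olshanskii02} found a finitely presented one. Lodha and Moore \cite{lodha16} found another among Monod's piecewise projective groups \cite{monod13}, and Lodha \cite{lodha20} proved that it is of type $\F_\infty$. Lodha and Zaremsky \cite{lodha23} then determined the finiteness properties of all its normal subgroups.

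For the first inclusion, progress stopped in dimension $2$. Grigorchuk \cite{grigorchuk98} gave the first finitely presented group in $\AG\setminus\EG$. Further examples come from branch groups \cite{bartholdi03} and the Basilica group \cite{grigorchuk02,bartholdi05}, and there is now a simple example \cite{openai_simple}. To our knowledge none of these is known to be of type $\F_3$. The standard candidate in higher dimensions was Thompson's group $F$, which is of type $\F_\infty$ \cite{brown84} and not elementary amenable \cite{cannon96}, but $F$ has recently been shown to be non-amenable \cite{openai_F}.

Our main result settles the problem in every finite dimension.

\begin{main:main}
For every $n\in\N$ there is an amenable group of type $\F_n$ that is not elementary amenable. It can be chosen not to be of type $\F_{n+1}$, and it can be chosen either inside or outside the class of subexponentially amenable groups.
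\end{main:main}

This follows from an embedding theorem for contracting self-similar groups. These include the first Grigorchuk group, the Basilica group, and all groups generated by finite bounded automata.

\begin{main:embed}
Let $G$ be a contracting group and let $n\in\N$. Then $G$ embeds in a group $\Gamma$ of type $\F_n$ with a normal subgroup $\Lambda$ such that $\Gamma/\Lambda$ is metabelian and every finitely generated subgroup of $\Lambda$ embeds in $G^m\rtimes\Sym(m)$ for some $m$. In particular, if $G$ is amenable then so is $\Gamma$.
\end{main:embed}

The point is the control on the overgroup. R\"over's simple group contains the Grigorchuk group and is of type $\F_\infty$ \cite{belk16}, and there is even a group of type $\F_\infty$ containing every finitely presented group \cite{openai_universal}, but both have non-abelian free subgroups.

Contracting groups are residually finite. A second construction, based on the first, reaches the simple amenable groups of Juschenko and Monod \cite{juschenko13}.

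\begin{main:simple}
For every $n\in\N$ there is an amenable group of type $\F_n$ that contains an infinite finitely generated simple group.
\end{main:simple}

If we ask only for the absence of free subgroups, we can treat all dimensions at once.

\begin{main:nf}
Every contracting group embeds in a non-amenable group of type $\F_\infty$ without non-abelian free subgroups. In particular, there is such a group containing an infinite finitely generated periodic group.
\end{main:nf}

We do not know whether an amenable group of type $\F_\infty$ can fail to be elementary amenable. Our amenable examples depend on $n$, and we explain the obstacle at the end of the paper.

The idea of the construction is as follows. Passing from an element of a contracting group $G$ to its sections makes it shorter, at the cost of multiplying the number of coordinates and introducing permutations of them. We start with infinitely many coordinates, permuted by a Houghton group $A$. Passing to sections then becomes an endomorphism $\varphi$ of the wreath product $W=G\wr A$. The group $W$ is usually not finitely presented. However, its classifying space has a subcomplex, with finite $n$-skeleton up to homotopy, into which the powers of $\varphi$ push every cell. The mapping torus of $\varphi$ on this subcomplex is a classifying space for the ascending HNN extension of $W$.

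Several ingredients have precedents. Ascending HNN extensions were used to obtain finite presentations in \cite{grigorchuk98,bartholdi03}. There the endomorphism pushes the group deeper into the tree, whereas ours goes the other way. Complexes defined by the nucleus of a contracting group appear in Nekrashevych's work \cite{nekrashevych14}. Our use of stabilizers of finite sets is modeled on the criterion of Bartholdi, Cornulier and Kochloukova for wreath products \cite{bartholdi15}. The argument in Section~\ref{sec:two_actions} is in the spirit of the work of Belk, Hyde and Matucci on finite germ extensions \cite{belk24}.

Section~\ref{sec:groups} collects background on contracting groups, and Section~\ref{sec:construction} defines the overgroups. Section~\ref{sec:topology} develops the topological tools, which we apply in Section~\ref{sec:main} to prove Theorems~\ref{thrm:embed} and~\ref{thrm:main}. Section~\ref{sec:two_actions} gives a finiteness criterion that is needed for both applications, and these occupy Sections~\ref{sec:simple} and~\ref{sec:nf}.

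\section{Contracting groups}\label{sec:groups}

All groups act on the left. Fix $d\ge2$, let $D=\{0,\dots,d-1\}$, and let $C=D^\N$ be the Cantor set of infinite words in $D$.

A group $G$ of homeomorphisms of $C$ is \emph{self-similar} if for all $g\in G$ and $i\in D$ there are $g(i)\in D$ and $g|_i\in G$ with
\[
g(i\xi)=g(i)\,g|_i(\xi)\qquad\text{for all }\xi\in C.
\]
The map $i\mapsto g(i)$ is then a permutation of $D$. Iterating, we obtain a word $g(v)$ and an element $g|_v\in G$, the \emph{section} of $g$ at $v$, for every finite word $v$. Note that $(g|_v)|_i=g|_{vi}$ and $(g|_v)^{-1}=g^{-1}|_{g(v)}$.

\begin{definition}[Contracting]
A self-similar group $G$ is \emph{contracting} if there is a finite set $\Nuc\subseteq G$ such that, for each $g\in G$, we have $g|_v\in\Nuc$ for all sufficiently long $v$.
\end{definition}

The smallest such $\Nuc$ is called the \emph{nucleus} \cite[Section~2.11]{nekrashevych05}. It consists of the elements that occur as $g|_v$ for some fixed $g$ and arbitrarily long $v$. By the two formulas above, the nucleus contains $1$ and is closed under inverses and sections.

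\begin{example}\label{ex:odometer}
Identify $C$ with the $d$-adic integers $\Z_d$ via $i\xi=i+d\xi$, and let $\Z$ act by translations. This action is self-similar, with $m|_i=\lfloor (m+i)/d\rfloor$. It is contracting, with nucleus $\{-1,0,1\}$.
\end{example}

\subsection{Classes of groups}\label{sec:classes}

The \emph{elementary operations} are taking subgroups, quotients, extensions and directed unions. The class $\EG$ is the closure of the finite and abelian groups under these operations. The class $\SG$ of \emph{subexponentially amenable} groups is the closure of the groups of subexponential growth. We have $\EG\subseteq\SG\subseteq\AG\subseteq\NF$, and all four classes are closed under the elementary operations. We will use the following facts.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The first Grigorchuk group is a contracting, infinite, finitely generated $2$-group of subexponential growth \cite{grigorchuk84}. Periodic groups in $\EG$ are locally finite \cite{chou80}, so it lies in $\SG\setminus\EG$.
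\item\label{G2} The Basilica group is contracting and is not in $\SG$ \cite{grigorchuk02}. It is amenable \cite{bartholdi05}.
\item\label{G3} Every contracting group lies in $\NF$ \cite{nekrashevych10}.
\end{enumerate}

\section{The groups $\Gamma(G,A)$}\label{sec:construction}

For a set $\Omega$ let $\FSym(\Omega)$ be the group of \emph{finitary} permutations of $\Omega$, that is, those with finite support. If a group $A$ acts on $\Omega$ and $I\subseteq\Omega$, then $A_I$ denotes the pointwise stabilizer of $I$.

\subsection{Absorbing groups}

\begin{definition}[Absorbing]\label{def:absorbing}
Let $\Omega$ be a countably infinite set and let $\iota\colon\Omega\times D\to\Omega$ be an injection. For $a\in\Sym(\Omega)$ define $\delta(a)\in\Sym(\Omega)$ by
\[
\delta(a)\,\iota(\omega,i)=\iota(a\omega,i),
\]
with $\delta(a)$ fixing every point outside the image of $\iota$. A group $A\le\Sym(\Omega)$ is \emph{absorbing} (with respect to $\iota$) if $\FSym(\Omega)\le A$ and $\delta(A)\le A$. It is \emph{$n$-absorbing} if, in addition, $A_I$ is of type $\F_n$ for every finite $I\subseteq\Omega$, including $I=\emptyset$.
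\end{definition}

Let $\Omega=\{0,\dots,n\}\times\Z_{\ge0}$, viewed as a union of $n+1$ rays. The \emph{Houghton group} $H_{n+1}$ consists of the permutations $a$ of $\Omega$ for which there are integers $m_0,\dots,m_n$ with $a(r,j)=(r,j+m_r)$ for all $r$ and all large $j$. It contains $\FSym(\Omega)$ as a normal subgroup with abelian quotient, so it is elementary amenable. Brown proved that $H_{n+1}$ is of type $\F_n$ but not $\F_{n+1}$ \cite[Section~5]{brown87}.

\begin{lemma}\label{lem:houghton}
The group $H_{n+1}$ is $n$-absorbing with respect to the bijection $\iota((r,j),i)=(r,dj+i)$.
\end{lemma}

\begin{proof}
If $a$ eventually translates the $r$th ray by $m_r$, then $\delta(a)$ eventually translates it by $dm_r$. So $H_{n+1}$ is absorbing. Given a finite set $I$, renumber the points of each ray that are not in $I$, in increasing order. This bijection $\Omega\setminus I\to\Omega$ is eventually a translation on each ray, so it conjugates $(H_{n+1})_I$ onto $H_{n+1}$.
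\end{proof}

\subsection{The endomorphism}

Let $G$ be self-similar and let $A\le\Sym(\Omega)$ be absorbing. Write $G^{(\Omega)}$ for the group of finitely supported functions $\Omega\to G$, and let
\[
W=G^{(\Omega)}\rtimes A
\]
be the permutational wreath product. It acts faithfully on $\Omega\times C$ by
\[
fa\,(\omega,\xi)=\bigl(a\omega,\ f(a\omega)\xi\bigr).
\]
We call the values of $f$ the \emph{labels} of $fa$.

Define an injection $\tau\colon\Omega\times C\to\Omega\times C$ by moving the first letter of the word into the first coordinate:
\[
\tau(\omega,i\xi)=(\iota(\omega,i),\xi).
\]
For $w\in W$ let $\varphi(w)$ act as $\tau w\tau^{-1}$ on the image of $\tau$, and as the identity elsewhere.

\begin{lemma}\label{lem:phi}
The map $\varphi$ is an injective endomorphism of $W$. Every non-trivial label of $\varphi^k(w)$ has the form $g|_v$, where $g$ is a label of $w$ and $v$ has length $k$.
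\end{lemma}

\begin{proof}
Clearly $\varphi$ is an injective homomorphism to $\Sym(\Omega\times C)$. Let $w=fa$ and put $g_\omega=f(a\omega)$. Then
\[
\varphi(w)\bigl(\iota(\omega,i),\xi\bigr)=\bigl(\iota(a\omega,g_\omega(i)),\ g_\omega|_i(\xi)\bigr).
\]
Thus $\varphi(w)$ permutes the first coordinates by $\delta(a)\sigma$, where $\sigma$ sends $\iota(\omega,i)$ to $\iota(\omega,g_\omega(i))$ and fixes all other points. Since almost all $g_\omega$ are trivial, $\sigma$ is finitary and almost all $g_\omega|_i$ are trivial. Hence $\varphi(w)\in W$, and its non-trivial labels are among the $g_\omega|_i$. The last claim follows by induction.
\end{proof}

\begin{definition}
The group $\Gamma(G,A)$ is the ascending HNN extension
\[
\Gamma(G,A)=\langle W,t\mid twt^{-1}=\varphi(w)\text{ for }w\in W\rangle .
\]
\end{definition}

This group also depends on $\iota$, which we omit from the notation. It contains $G$ and $A$, and each of its elements can be written as $t^{-k}wt^{\ell}$ with $k,\ell\ge0$ and $w\in W$.

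\begin{lemma}\label{lem:class}
If $G$ and $A$ both lie in one of the classes $\EG$, $\SG$, $\AG$, $\NF$, then so does $\Gamma(G,A)$.
\end{lemma}

\begin{proof}
The group $W$ is an extension of a directed union of finite powers of $G$ by $A$. The group $\Gamma(G,A)$ is an extension of the directed union $\bigcup_k t^{-k}Wt^k$ by $\Z$.
\end{proof}

\begin{remark}\label{rmk:concrete}
If $\iota$ is a bijection, as in Lemma~\ref{lem:houghton}, then $\tau$ is a homeomorphism, and letting $t$ act as $\tau$ defines an action of $\Gamma(G,A)$ on $\Omega\times C$. This action is faithful. Indeed, $t^{-k}wt^\ell$ scales the product of counting measure and uniform measure by $d^{\ell-k}$, so it can act trivially only if $k=\ell$ and $w=1$.
\end{remark}

\section{Mapping tori and Borel constructions}\label{sec:topology}

Call a space \emph{$n$-finite} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. A map is \emph{$n$-connected} if it induces isomorphisms on $\pi_k$ for $k<n$ and a surjection on $\pi_n$. We write $M(u)$ for the mapping torus of a self-map $u$. We do not distinguish between a simplicial set and its realization.

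\begin{lemma}\label{lem:nfinite}
Let $Y$ and $Y'$ be connected CW complexes, with $Y$ $n$-finite.
\begin{enumerate}
\item If there is an $n$-connected map $Y\to Y'$, then $Y'$ is $n$-finite.
\item For every map $u\colon Y\to Y$, the mapping torus $M(u)$ is $n$-finite.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Y$ has finite $n$-skeleton and $u$ is cellular, since conjugating a self-map by a homotopy equivalence, or changing it by a homotopy, preserves the homotopy type of its mapping torus. In (1), the space $Y'$ is obtained from $Y$, up to homotopy, by attaching cells of dimension greater than $n$ \cite[Corollary~4.19]{hatcher02}. In (2), the cells of $M(u)$ are $e$ and $e\times(0,1)$ for the cells $e$ of $Y$.
\end{proof}

\subsection{Borel constructions}

For a group $A$, let $EA$ be the contractible simplicial set whose $k$-simplices are the tuples $(a_0,\dots,a_k)\in A^{k+1}$, and let $BA=A\backslash EA$. If $A$ acts on a space $Z$, the \emph{Borel construction} is $Z_{hA}=A\backslash(Z\times EA)$. It is a fiber bundle over $BA$ with fiber $Z$. The next lemma is standard, see \cite[Section~6.1]{geoghegan08}.

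\begin{lemma}\label{lem:borel}
Let $A$ act on a simplicial set $Z$ with finitely many orbits of simplices in each dimension, and with simplex stabilizers of type $\F_n$. Then $Z_{hA}$ is $n$-finite.
\end{lemma}

\begin{proof}
The stabilizer $A_e$ of a non-degenerate simplex $e$ fixes the corresponding cell pointwise. So the Borel construction on the $k$-skeleton of $Z$ is obtained from that on the $(k-1)$-skeleton by gluing on a copy of $(A_e\backslash EA)\times\mathbb{D}^k$ along $(A_e\backslash EA)\times\partial\mathbb{D}^k$, for each orbit of non-degenerate $k$-simplices $e$. Working by induction on $k$, replace each $A_e\backslash EA$ by a $K(A_e,1)$ with finite $n$-skeleton and each gluing map by a cellular one. This does not change the homotopy type. The result has one $(j+k)$-cell for each orbit of such $k$-simplices $e$ and each $j$-cell of the chosen $K(A_e,1)$.
\end{proof}

If $Z$ is $(n-1)$-connected then $Z_{hA}\to BA$ is $n$-connected, so we recover a form of Brown's criterion \cite{brown87}.

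\begin{corollary}\label{cor:brown}
In the setting of Lemma~\ref{lem:borel}, if $Z$ is $(n-1)$-connected then $A$ is of type $\F_n$. \qed
\end{corollary}

\subsection{Attractors}

Let $W$ be any group and let $S\subseteq W$ satisfy $1\in S=S^{-1}$. Define $E(W,S)\subseteq EW$ to consist of the simplices $(w_0,\dots,w_k)$ with $w_i^{-1}w_j\in S$ for all $i,j$. This is a $W$-invariant simplicial subset, and we put
\[
B(W,S)=W\backslash E(W,S)\subseteq BW.
\]
It has a single vertex. If $S$ is finite then it has finitely many simplices in each dimension. In general it is not aspherical, and its fundamental group is not $W$.

\begin{proposition}\label{prop:attractor}
Let $\varphi$ be an injective endomorphism of $W$. Suppose that $\varphi(S)\subseteq S$, and that for each $w\in W$ there is $k$ with $\varphi^k(w)\in S$. If $B(W,S)$ is $n$-finite, then the ascending HNN extension $\Gamma$ of $W$ along $\varphi$ is of type $\F_n$.
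\end{proposition}

\begin{proof}
Write $\varphi$ also for the induced self-map of $BW$, which preserves $B(W,S)$. Let
\[
M=\bigl(BW\times[0,1]\bigr)\big/\bigl((y,1)\sim(\varphi(y),0)\bigr)
\]
be its mapping torus, and let $M_S\subseteq M$ be the mapping torus of its restriction to $B(W,S)$. Since $\varphi$ is injective, $M$ is a $K(\Gamma,1)$ \cite[Theorem~1B.11]{hatcher02}. By Lemma~\ref{lem:nfinite}, $M_S$ is $n$-finite. So it is enough to show that the inclusion $M_S\to M$ is a homotopy equivalence.

For $s\ge0$ define $\Phi_s\colon M\to M$ by
\[
\Phi_s[y,r]=[\varphi^{k}(y),\,r+s-k],\qquad k=\lfloor r+s\rfloor.
\]
This is a continuous semiflow starting at the identity, and it preserves $M_S$. A compact subset of $M$ lies in the image of $Y\times[0,1]$ for some finite subcomplex $Y$ of $BW$. The simplices $(w_0,\dots,w_k)$ of $Y$ give rise to only finitely many elements $w_i^{-1}w_j$, and some power of $\varphi$ sends all of these into $S$. This power sends $Y$ into $B(W,S)$. Hence $\Phi_s$ carries the compact set into $M_S$ for large $s$.

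It follows that every map $(\mathbb{D}^j,\partial\mathbb{D}^j)\to(M,M_S)$ is homotopic, through maps of pairs, to a map into $M_S$. Thus all relative homotopy groups of $(M,M_S)$ vanish, and Whitehead's theorem applies.
\end{proof}

\section{The finiteness properties of $\Gamma(G,A)$}\label{sec:main}

We now return to the wreath product $W=G^{(\Omega)}\rtimes A$ and the endomorphism $\varphi$ from Section~\ref{sec:construction}.

\begin{theorem}\label{thrm:general}
If $G$ is contracting and $A$ is $n$-absorbing, then $\Gamma(G,A)$ is of type $\F_n$.
\end{theorem}

\begin{proof}
Let $\Nuc$ be the nucleus of $G$, and let $S\subseteq W$ be the set of elements all of whose labels lie in $\Nuc$. Then $1\in S=S^{-1}$. Since $\Nuc$ is closed under sections, Lemma~\ref{lem:phi} gives $\varphi(S)\subseteq S$. Any $w\in W$ has only finitely many distinct labels, so the same lemma and contraction give $\varphi^k(w)\in S$ for large $k$. By Proposition~\ref{prop:attractor}, it remains to prove that $B(W,S)$ is $n$-finite.

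\medskip
\noindent\textbf{Step 1: $B(W,S)$ is a Borel construction.}
Let $K=B(G,\Nuc)$. It has one vertex and finitely many simplices in each dimension. Call a simplex of $K$ \emph{trivial} if it is a degeneracy of the vertex. Let $P$ be the simplicial set whose $k$-simplices are the families $(\kappa_\omega)_{\omega\in\Omega}$ of $k$-simplices of $K$ in which almost all $\kappa_\omega$ are trivial. The group $A$ acts on $P$ by permuting coordinates. We claim that
\[
B(W,S)\cong P_{hA}.
\]
Let $\Nuc^{(\Omega)}\subseteq G^{(\Omega)}$ be the set of functions with values in $\Nuc$. The labels of $(fa)^{-1}(f'a')$ are exactly the values of $f^{-1}f'$. Hence
\[
(f_0a_0,\dots,f_ka_k)\longmapsto\bigl((f_0,\dots,f_k),(a_0,\dots,a_k)\bigr)
\]
is an isomorphism from $E(W,S)$ to $E(G^{(\Omega)},\Nuc^{(\Omega)})\times EA$. Under this isomorphism $G^{(\Omega)}$ acts on the first factor only, while $A$ acts diagonally, permuting the coordinates in the first factor. The quotient of the first factor by $G^{(\Omega)}$ is $P$, which proves the claim.

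\medskip
\noindent\textbf{Step 2: Bounding the supports.}
The \emph{support} of a simplex $(\kappa_\omega)$ of $P$ is the finite set of $\omega$ with $\kappa_\omega$ non-trivial. Let $P_n\subseteq P$ consist of the simplices whose support has at most $n$ elements. This is an $A$-invariant simplicial subset.

As a space, $P$ is the directed union of the products $K^I$ over the finite sets $I\subseteq\Omega$, and $P_n$ is the union of those with $|I|\le n$. Give each $K^I$ its product cell structure. Since $K$ has only one vertex, a product cell that does not lie in $P_n$ has more than $n$ factors of positive dimension. So $P_n$ contains the $n$-skeleton of $P$ for this cell structure, and the inclusion $P_n\to P$ is $n$-connected. The map $(P_n)_{hA}\to P_{hA}$ of bundles over $BA$ is then $n$-connected as well. By Lemma~\ref{lem:nfinite} it suffices to show that $(P_n)_{hA}$ is $n$-finite.

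\medskip
\noindent\textbf{Step 3: Orbits and stabilizers.}
A $k$-simplex of $P_n$ amounts to a choice of at most $n$ points of $\Omega$, together with one of finitely many $k$-simplices of $K$ for each of them. Since $A$ contains $\FSym(\Omega)$, there are finitely many orbits of $k$-simplices. The stabilizer of a simplex with support $I$ lies between $A_I$ and the setwise stabilizer of $I$. It therefore contains $A_I$ with finite index, and so is of type $\F_n$. Lemma~\ref{lem:borel} now shows that $(P_n)_{hA}$ is $n$-finite.
\end{proof}

\subsection{Amenable groups of type $\F_n$}

We first apply Theorem~\ref{thrm:general} to the Houghton groups.

\begin{theorem}\label{thrm:embed}
Let $G$ be a contracting group and let $n\in\N$. Then $G$ embeds in a group $\Gamma$ of type $\F_n$ with a normal subgroup $\Lambda$ such that $\Gamma/\Lambda$ is metabelian and every finitely generated subgroup of $\Lambda$ embeds in $G^m\rtimes\Sym(m)$ for some $m$. In particular, if $G$ is amenable then so is $\Gamma$.
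\end{theorem}

\begin{proof}
Take $\Gamma=\Gamma(G,H_{n+1})$, which is of type $\F_n$ by Lemma~\ref{lem:houghton} and Theorem~\ref{thrm:general}. The subgroup $W_0=G^{(\Omega)}\rtimes\FSym(\Omega)$ is normal in $W$ with abelian quotient, and $\varphi(W_0)\le W_0$ by the proof of Lemma~\ref{lem:phi}. Hence the directed union $\Lambda=\bigcup_k t^{-k}W_0t^k$ is normal in $\Gamma$. The image of $\bigcup_k t^{-k}Wt^k$ in $\Gamma/\Lambda$ is an abelian normal subgroup with cyclic quotient. Finally, a finitely generated subgroup of $\Lambda$ is conjugate into $W_0$, and so into $G^I\rtimes\Sym(I)$ for some finite $I\subseteq\Omega$.
\end{proof}

\begin{theorem}\label{thrm:main}
For every $n\in\N$ there is an amenable group of type $\F_n$ that is not elementary amenable. It can be chosen not to be of type $\F_{n+1}$, and it can be chosen either inside or outside the class of subexponentially amenable groups.
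\end{theorem}

\begin{proof}
Let $\Gamma=\Gamma(G,H_{n+1})$. If $G$ is the first Grigorchuk group, then $\Gamma\in\SG$ by \ref{G1} and Lemma~\ref{lem:class}, and $\Gamma\notin\EG$ because $\Gamma$ contains $G$. If $G$ is the Basilica group, then in the same way \ref{G2} gives $\Gamma\in\AG\setminus\SG$. In both cases $\Gamma$ is of type $\F_n$. The product $\Gamma\times H_{n+1}$ is also of type $\F_n$ and lies in the same classes as $\Gamma$. It is not of type $\F_{n+1}$, since this property passes to retracts.
\end{proof}

For the first Grigorchuk group, Theorem~\ref{thrm:embed} also shows that $\Gamma$ is an extension of a periodic group by a metabelian group. We have not determined the exact finiteness length of $\Gamma$ itself.

\section{Groups with two nearly equal actions}\label{sec:two_actions}

In both applications we meet a group with two actions on the same set that differ only by finitary permutations. The following criterion reduces its finiteness properties to those of the subgroup on which the actions agree.

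\begin{proposition}\label{prop:two_actions}
Let $O$ be an infinite set and let $\rho_1,\rho_2\colon\Pi\to\Sym(O)$ be homomorphisms such that $c(g)=\rho_2(g)\rho_1(g)^{-1}$ is finitary for every $g\in\Pi$. Let $\Pi^0$ be the subgroup on which $\rho_1$ and $\rho_2$ agree. Assume the following.
\begin{enumerate}
\item The map $c\colon\Pi\to\FSym(O)$ is surjective.
\item The group $\Pi^0$ has finitely many orbits on $O^k$ for every $k$.
\item The group $\Pi^0_J$ is of type $\F_n$ for every finite $J\subseteq O$.
\end{enumerate}
Then, for every finite $I\subseteq O$, the pointwise stabilizer $\Pi_I$ of $I$ under $\rho_2$ is of type $\F_n$. In particular $\Pi$ is of type $\F_n$.
\end{proposition}

The proof uses the \emph{chessboard complex} $\Delta_m$. This is the simplicial complex whose simplices are the injections from non-empty subsets of an $m$-element set into that set, with faces given by restriction. It is $(\lfloor(2m+1)/3\rfloor-2)$-connected \cite{bjorner94}.

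\begin{proof}
Let $\PP$ be the set of pairs $(J,\sigma\Sym(J))$, where $J\subseteq O$ is finite and $\sigma\in\FSym(O)$, ordered by inclusion in both coordinates. This poset is directed, so its nerve is contractible. The group $\Pi$ acts on it by
\[
g\cdot(J,\sigma\Sym(J))=\bigl(\rho_1(g)J,\ \rho_2(g)\,\sigma\Sym(J)\,\rho_1(g)^{-1}\bigr).
\]
The second coordinate is the coset of $\Sym(\rho_1(g)J)$ containing the finitary permutation $\rho_2(g)\sigma\rho_1(g)^{-1}$. Let $\PP_m$ be the invariant subposet defined by $|J|\le m$.

\medskip
\noindent\textbf{Connectivity.}
Put $v_J=(J,\Sym(J))$. The elements strictly below $v_J$ are the pairs $(J',\sigma\Sym(J'))$ with $J'\subsetneq J$ and $\sigma\in\Sym(J)$. Such a pair corresponds to the injection $\sigma|_{J\setminus J'}\colon J\setminus J'\to J$, and this identifies the poset below $v_J$ with the opposite of the face poset of $\Delta_{|J|}$. The poset below $(J,\sigma\Sym(J))$ is isomorphic to it, via left multiplication by $\sigma$. Thus the nerve of $\PP_m$ is obtained from that of $\PP_{m-1}$ by coning off copies of $\Delta_m$. For all large $m$ these are $(n-1)$-connected. Hence we can fix $m$ such that $\PP_m\to\PP$ is $n$-connected, and then $\PP_m$ is $(n-1)$-connected.

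\medskip
\noindent\textbf{The action of $\Pi$.}
If $c(g)=\sigma$, then $g$ sends $v_{\rho_1(g)^{-1}J}$ to $(J,\sigma\Sym(J))$. So by (1) every orbit contains some $v_J$, and by (2) there are finitely many orbits in $\PP_m$. The stabilizer of $v_J$ is
\[
\Pi(J)=\{g\in\Pi\mid \rho_1(g)J=J\text{ and }c(g)\in\Sym(J)\}.
\]
It preserves $J$ under both actions, and the kernel of the resulting homomorphism to $\Sym(J)\times\Sym(J)$ is $\Pi^0_J$. So $\Pi^0_J$ has finite index in $\Pi(J)$.

\medskip
\noindent\textbf{The action of $\Pi_I$.}
The $\Pi_I$-orbits in $\Pi\cdot v_J$ correspond to the $\Pi(J)$-orbits in $\Pi/\Pi_I$, and $\Pi/\Pi_I$ embeds equivariantly in $O^{|I|}$ via $\rho_2$. By (2), the subgroup $\Pi^0_J$ already has finitely many orbits on $O^{|I|}$. Hence $\Pi_I$ has finitely many orbits in $\PP_m$. The stabilizer of $g\cdot v_J$ in $\Pi_I$ is conjugate to $\Pi(J)\cap\Pi_{I'}$, where $I'=\rho_2(g)^{-1}I$. This group contains $\Pi^0_{J\cup I'}$ with finite index, so it is of type $\F_n$ by (3).

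Each element of $\PP_m$ has only finitely many elements below it. Therefore $\Pi_I$ has finitely many orbits of simplices of each dimension in the nerve of $\PP_m$, and the stabilizer of a simplex has finite index in the stabilizer of its largest vertex. Corollary~\ref{cor:brown} finishes the proof.
\end{proof}

\section{Application: Amenable groups of type $\F_n$ with simple subgroups}\label{sec:simple}

The goal of this section is the following.

\begin{theorem}\label{thrm:simple}
For every $n\in\N$ there is an amenable group of type $\F_n$ that contains an infinite finitely generated simple group.
\end{theorem}

For a minimal homeomorphism $T$ of a Cantor set, the \emph{topological full group} $[[T]]$ is the group of homeomorphisms that agree locally with powers of $T$. Juschenko and Monod proved that $[[T]]$ is amenable \cite{juschenko13}. Matui proved that its commutator subgroup is an infinite simple group, which is finitely generated when $T$ is a subshift \cite{matui06}.

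Throughout the section $d=3$, the group $G=\Z$ acts on $\Z_3$ as in Example~\ref{ex:odometer}, and $A=H_{n+1}$. By Remark~\ref{rmk:concrete} we can view the amenable group $\Gamma=\Gamma(\Z,A)$ as a group of homeomorphisms of $X=\Omega\times\Z_3$, with
\[
t(\omega,i+3\xi)=(\iota(\omega,i),\xi).
\]
It preserves the subset $O=\Omega\times\Z$. We will split each point of $O$ in two, and enlarge $\Gamma$ so that the two halves can move independently.

\subsection{The action of $\Gamma$ on $O$}

By a \emph{ball of level $k$} we mean a set $\{\omega\}\times(j+3^k\Z_3)$ with $0\le j<3^k$. Note that $t^k$ maps such a ball onto a ball of level $0$, via $j+3^k\xi\mapsto\xi$.

\begin{lemma}\label{lem:stabs}
For every $k$, the group $\Gamma$ is transitive on $k$-tuples of distinct points of $O$. The pointwise stabilizer of every finite subset of $O$ is of type $\F_n$.
\end{lemma}

\begin{proof}
Given finitely many distinct points of $O$, a high power of $t$ moves them into distinct balls of level $0$. An element of $W$ then moves them to the points $(\omega_1,0),\dots,(\omega_k,0)$, for any prescribed distinct $\omega_1,\dots,\omega_k$. This proves the first claim, and reduces the second to sets of the form $I\times\{0\}$.

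Choose $\sigma\in\FSym(\Omega)$ with $\sigma\iota(\omega,0)=\omega$ for all $\omega\in I$, and put $\iota'=\sigma\circ\iota$ and $t'=\sigma t$. Then $t'$ fixes $I\times\{0\}$ pointwise. Moreover $t'Wt'^{-1}\le W$, so every element of $\Gamma$ has the form $t'^{-k}wt'^{\ell}$. The stabilizer of $I\times\{0\}$ in $\Gamma$ therefore consists of the elements of this form with $w$ in
\[
W'=W_{I\times\{0\}}=\Z^{(\Omega\setminus I)}\rtimes A_I .
\]
So it is the ascending HNN extension of $W'$ along conjugation by $t'$.

Since $\iota'$ is injective and $\iota'(I\times\{0\})=I$, it restricts to an injection $(\Omega\setminus I)\times D\to\Omega\setminus I$. For $a\in A_I$, the permutation $\sigma\delta(a)\sigma^{-1}\in A$ sends $\iota'(\omega,i)$ to $\iota'(a\omega,i)$, and in particular it fixes $\iota'(I\times D)\supseteq I$ pointwise. Hence $A_I$, acting on $\Omega\setminus I$, is $n$-absorbing with respect to this injection. As $t'(\omega,i+3\xi)=(\iota'(\omega,i),\xi)$, conjugation by $t'$ is the associated endomorphism of $W'$. The stabilizer is thus $\Gamma(\Z,A_I)$, and Theorem~\ref{thrm:general} applies.
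\end{proof}

\subsection{The group $\Pi$}

For $0\ne\xi\in\Z_3$ let $\lambda(\xi)\in\{1,2\}$ be the first non-zero digit of $\xi$. The function $\lambda$ is locally constant on $\Z_3\setminus\{0\}$ and satisfies $\lambda(3\xi)=\lambda(\xi)$. Consider the compact space
\[
Y=\bigl\{(\xi,u)\in\Z_3\times\{1,2\}^\Z \bigm| u(m)=\lambda(\xi+m)\text{ whenever }\xi+m\ne0\bigr\},
\]
with the homeomorphism $T(\xi,u)=(\xi+1,u(\,\cdot+1))$. The projection $Y\to\Z_3$ has one point over each non-integer. Over an integer $q$ it has two points $q^1,q^2$, where $q^\varepsilon$ is the one with $u(-q)=\varepsilon$. These differ only in the coordinate $u(-q)$, and $T(q^\varepsilon)=(q+1)^\varepsilon$.

\begin{lemma}\label{lem:subshift}
The points over non-integers are dense in $Y$, the map $(\xi,u)\mapsto u$ is injective on $Y$, and $T$ is minimal. Hence $(Y,T)$ is an infinite minimal subshift.
\end{lemma}

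\begin{proof}
The point $q^\varepsilon$ is the limit of the points over $q+3^k(\varepsilon+3\eta)$ as $k\to\infty$, for any non-integer $\eta$. This proves density. A non-empty closed invariant subset of $Y$ projects onto $\Z_3$, so it contains this dense set, and $T$ is minimal.

The sequence $u$ is constant on two of the three residue classes modulo $3$, and is non-constant on the class of those $m$ with $\xi+m\equiv0$. So $u$ determines the first digit $i$ of $\xi$. Writing $\xi=i+3\xi'$ and $u'(m)=u(3m-i)$, we have $(\xi',u')\in Y$. By induction $u$ determines all digits of $\xi$.
\end{proof}

Let $\widehat X=\Omega\times Y$. It projects onto $X$, with two points $p^1,p^2$ over each $p\in O$. Call a map of the form $(\omega,y)\mapsto(\omega',T^my)$, with $\omega$, $\omega'$ and $m$ fixed, a \emph{translation}. Let $N$ be the group of compactly supported homeomorphisms of $\widehat X$ that agree locally with translations.

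\begin{lemma}\label{lem:N}
The group $N$ is amenable and contains an infinite finitely generated simple group.
\end{lemma}

\begin{proof}
The group $N$ is the directed union of the subgroups supported in $I\times Y$, for finite $I\subseteq\Omega$. Identify $I$ with $\{0,\dots,k-1\}$, and define a minimal homeomorphism $T_k$ of $I\times Y$ by $T_k(j,y)=(j+1,y)$ for $j<k-1$ and $T_k(k-1,y)=(0,Ty)$. The translation $(j,y)\mapsto(j',T^my)$ is a restriction of $T_k^{km+j'-j}$. So the subgroup supported in $I\times Y$ is $[[T_k]]$, which is amenable. For $k=1$, its commutator subgroup is infinite, finitely generated and simple by Lemma~\ref{lem:subshift}.
\end{proof}

The action of $\Gamma$ on $X$ lifts to $\widehat X$. The elements of $W$ lift to maps that are translations on each $\{\omega\}\times Y$. In the notation of the proof of Lemma~\ref{lem:subshift}, the element $t$ lifts to the homeomorphism
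\[
(\omega,(i+3\xi',u))\longmapsto(\iota(\omega,i),(\xi',u')).
\]
Lifts are unique by density, so they define an action, and it satisfies $\gamma(p^\varepsilon)=(\gamma p)^\varepsilon$ for $\gamma\in\Gamma$ and $p\in O$.

The group $\Gamma$ normalizes $N$. This is clear for $W$. For $t^{\pm1}$ it can be checked in $X$, by density. There $t$ is locally given by $\xi\mapsto(\xi-i)/3$, so conjugating a translation by $t$ or by $t^{-1}$ gives locally a translation by an integer. We now define
\[
\Pi=N\Gamma .
\]
It is amenable, being an extension of $N$ by a quotient of $\Gamma$.

\subsection{The proof that $\Pi$ is of type $\F_n$}

\begin{proof}[Proof of Theorem~\ref{thrm:simple}]
By Lemma~\ref{lem:N} it remains to show that $\Pi$ is of type $\F_n$. Define actions $\rho_1,\rho_2$ of $\Pi$ on $O$ by $g(p^\varepsilon)=(\rho_\varepsilon(g)p)^\varepsilon$. They agree on $\Gamma$, so $c(h\gamma)=c(h)$ for $h\in N$ and $\gamma\in\Gamma$. We check the hypotheses of Proposition~\ref{prop:two_actions}.

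For $h\in N$, let $\theta_h\colon\widehat X\to\Omega\times\Z$ record the pair $(\omega',m)$ of the translation by which $h$ acts near a given point. This function is locally constant, and $\rho_1(h)p=\rho_2(h)p$ if and only if $\theta_h(p^1)=\theta_h(p^2)$. On each of the finitely many sets $\{\omega\}\times Y$ where $h$ is not the identity, $\theta_h$ depends on only finitely many coordinates of $u$, by Lemma~\ref{lem:subshift}. So $\theta_h(p^1)=\theta_h(p^2)$ for almost all $p$, and $c(h)$ is finitary.

Suppose that $c(h)=1$. Then $\theta_h$ descends to a locally constant function on $X$. Since $h$ has compact support, this function is constant on every ball of level $k$, for some $k$. Hence $t^kht^{-k}$ is a translation on each $\{\omega\}\times Y$, and is the identity on almost all of them. That is, $t^kht^{-k}\in W$, and so $h\in\Gamma$. This shows that $\Pi^0=\Gamma$. Hypotheses (2) and (3) now follow from Lemma~\ref{lem:stabs}.

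For (1), let $J\subseteq O$ be finite and let $\sigma\in\Sym(J)$. Choose $k$ such that the points of $J$ lie in distinct balls of level $k$. For $p=(\omega,q)\in J$ put
\[
V_p=\{(\omega,(\xi,u))\in\widehat X\mid \xi\in q+3^k\Z_3\text{ and }u(-q)=2\}.
\]
These are disjoint compact open sets, and the translation that takes $p^2$ to $(\sigma p)^2$ takes $V_p$ onto $V_{\sigma p}$. Let $h\in N$ act by these translations on the sets $V_p$, and trivially elsewhere. The set $V_p$ contains $p^2$ but not $p^1$, and it does not separate $r^1$ from $r^2$ for any other $r\in O$. Hence $\rho_1(h)$ and $\rho_2(h)$ agree outside $J$, while on $J$ they are the identity and $\sigma$ respectively. Thus $c(h)=\sigma$.
\end{proof}

\section{Application: Exotic groups of type $\F_\infty$ without free subgroups}\label{sec:nf}

To reach type $\F_\infty$ we need one group that is $n$-absorbing for all $n$. We build it from the largest Lodha--Moore group $L={}_yG_y$. This is the group of order-preserving homeomorphisms of $\{0,1\}^\N$ generated by elements $x_s$ and $y_s$, indexed by the finite binary words $s$. Here $x_s$ and $y_s$ act on the words with prefix $s$ as two fixed homeomorphisms $x$ and $y$, and act trivially elsewhere \cite[Section~1]{lodha23}. The $x_s$ generate Thompson's group $F$.

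Let $\Omega$ be the set of infinite words of the form $s10^\infty$. It corresponds to $\Q$ in the piecewise projective model of $L$. The group $L$ fixes $0^\infty$ and acts faithfully on $\Omega$. We will use the following facts.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The group $L$ is non-amenable and lies in $\NF$ \cite{monod13,lodha16}. It is of type $\F_\infty$ \cite{lodha20,lodha23}.
\item\label{L2} For every $k$, the group $L$ is transitive on increasing $k$-tuples in $\Omega$, and the pointwise stabilizer of $k$ points is isomorphic to $L^{k+1}$ \cite[Section~6.3]{lodha23}.
\end{enumerate}

A finitary permutation that preserves a linear order is trivial. So $L$ and $\FSym(\Omega)$ generate a subgroup
\[
A=\FSym(\Omega)\rtimes L
\]
of $\Sym(\Omega)$. With $F$ in place of $L$ this is the quasi-automorphism group $QF$, which is known to be of type $\F_\infty$ \cite{nucinkis18}.

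\begin{lemma}\label{lem:LM}
For every $d\ge2$ and every $n$, the group $A$ is $n$-absorbing with respect to $\iota(\omega,i)=1^i0\omega$.
\end{lemma}

\begin{proof}
If $\sigma$ is finitary then so is $\delta(\sigma)$. As permutations of $\Omega$ we have
\[
\delta(x_s)=\prod_{i\in D}x_{1^i0s}\qquad\text{and}\qquad\delta(y_s)=\prod_{i\in D}y_{1^i0s}.
\]
Indeed, a point of $\Omega$ outside the image of $\iota$ either has none of the prefixes $1^i0$, or equals $1^i00^\infty$ for some $i$, and in both cases it is fixed by these products. So $A$ is absorbing.

For $\sigma\in\FSym(\Omega)$ and $\ell\in L$ put $\rho_1(\sigma\ell)=\ell$ and $\rho_2(\sigma\ell)=\sigma\ell$. Then $c(\sigma\ell)=\sigma$, and the two actions agree exactly on $L$. By \ref{L1} and \ref{L2}, the hypotheses of Proposition~\ref{prop:two_actions} hold for every $n$. Hence $A_I$ is of type $\F_\infty$ for every finite $I\subseteq\Omega$.
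\end{proof}

\begin{theorem}\label{thrm:nf}
Every contracting group embeds in a non-amenable group of type $\F_\infty$ without non-abelian free subgroups. In particular, there is such a group containing an infinite finitely generated periodic group.
\end{theorem}

\begin{proof}
Let $G$ be contracting and let $A$ be as above. Then $\Gamma(G,A)$ is of type $\F_\infty$ by Lemma~\ref{lem:LM} and Theorem~\ref{thrm:general}. It is non-amenable because it contains $L$. Both $G$ and $A$ lie in $\NF$, by \ref{G3} and \ref{L1}, so $\Gamma(G,A)$ does too by Lemma~\ref{lem:class}. For the last statement take $G$ to be the first Grigorchuk group.
\end{proof}

The same proof works with $F$ in place of $L$, using \cite{openai_F} for non-amenability. An amenable group that is $n$-absorbing for every $n$ would give an amenable version of Theorem~\ref{thrm:nf} for amenable $G$. However, such a group cannot itself be elementary amenable. It would contain arbitrarily large finite subgroups, whereas Kropholler proved that the finite subgroups of an elementary amenable group of type $\F_\infty$ have bounded order \cite{kropholler93}. So our method does not decide the last remaining case of Day's problem for the properties $\F_n$:

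\begin{question}
Is there an amenable group of type $\F_\infty$ that is not elementary amenable?
\end{question}

\begin{thebibliography}{BLVZ94}

\bibitem[Bar03]{bartholdi03}
L.~Bartholdi, \emph{Endomorphic presentations of branch groups}, J. Algebra \textbf{268} (2003), 419--443.

\bibitem[BCK15]{bartholdi15}
L.~Bartholdi, Y.~de Cornulier, and D.~H. Kochloukova, \emph{Homological finiteness properties of wreath products}, Q. J. Math. \textbf{66} (2015), 437--457.

\bibitem[BV05]{bartholdi05}
L.~Bartholdi and B.~Vir\'ag, \emph{Amenability via random walks}, Duke Math. J. \textbf{130} (2005), 39--56.

\bibitem[BHM24]{belk24}
J.~Belk, J.~Hyde, and F.~Matucci, \emph{Finite germ extensions}, preprint, 2024.

\bibitem[BM16]{belk16}
J.~Belk and F.~Matucci, \emph{R\"over's simple group is of type $F_\infty$}, Publ. Mat. \textbf{60} (2016), 501--524.

\bibitem[BLVZ94]{bjorner94}
A.~Bj\"orner, L.~Lov\'asz, S.~T. Vre\'cica, and R.~T. \v{Z}ivaljevi\'c, \emph{Chessboard complexes and matching complexes}, J. London Math. Soc. (2) \textbf{49} (1994), 25--39.

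\bibitem[Bro87]{brown87}
K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra \textbf{44} (1987), 45--75.

\bibitem[BG84]{brown84}
K.~S. Brown and R.~Geoghegan, \emph{An infinite-dimensional torsion-free $FP_\infty$ group}, Invent. Math. \textbf{77} (1984), 367--381.

\bibitem[CFP96]{cannon96}
J.~W. Cannon, W.~J. Floyd, and W.~R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. (2) \textbf{42} (1996), 215--256.

\bibitem[Cho80]{chou80}
C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

\bibitem[Day57]{day57}
M.~M. Day, \emph{Amenable semigroups}, Illinois J. Math. \textbf{1} (1957), 509--544.

\bibitem[Geo08]{geoghegan08}
R.~Geoghegan, \emph{Topological methods in group theory}, Graduate Texts in Mathematics 243, Springer, 2008.

\bibitem[Gri84]{grigorchuk84}
R.~I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{48} (1984), 939--985.

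\bibitem[Gri98]{grigorchuk98}
R.~I. Grigorchuk, \emph{An example of a finitely presented amenable group not belonging to the class $EG$}, Sb. Math. \textbf{189} (1998), 75--95.

\bibitem[G\.Z02]{grigorchuk02}
R.~I. Grigorchuk and A.~\.Zuk, \emph{On a torsion-free weakly branch group defined by a three state automaton}, Internat. J. Algebra Comput. \textbf{12} (2002), 223--246.

\bibitem[Hat02]{hatcher02}
A.~Hatcher, \emph{Algebraic topology}, Cambridge University Press, 2002.

\bibitem[JM13]{juschenko13}
K.~Juschenko and N.~Monod, \emph{Cantor systems, piecewise translations and simple amenable groups}, Ann. of Math. (2) \textbf{178} (2013), 775--787.

\bibitem[Kro93]{kropholler93}
P.~H. Kropholler, \emph{On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra \textbf{90} (1993), 55--67.

\bibitem[Lod20]{lodha20}
Y.~Lodha, \emph{A nonamenable type $F_\infty$ group of piecewise projective homeomorphisms}, J. Topol. \textbf{13} (2020), 1767--1838.

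\bibitem[LM16]{lodha16}
Y.~Lodha and J.~T. Moore, \emph{A nonamenable finitely presented group of piecewise projective homeomorphisms}, Groups Geom. Dyn. \textbf{10} (2016), 177--200.

\bibitem[LZ20]{lodha23}
Y.~Lodha and M.~C.~B. Zaremsky, \emph{The BNSR-invariants of the Lodha--Moore groups, and an exotic simple group of type $\F_\infty$}, arXiv version, July 2020.

\bibitem[Mat06]{matui06}
H.~Matui, \emph{Some remarks on topological full groups of Cantor minimal systems}, Internat. J. Math. \textbf{17} (2006), 231--251.

\bibitem[Mon13]{monod13}
N.~Monod, \emph{Groups of piecewise projective homeomorphisms}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 4524--4527.

\bibitem[Nek05]{nekrashevych05}
V.~Nekrashevych, \emph{Self-similar groups}, Mathematical Surveys and Monographs 117, Amer. Math. Soc., 2005.

\bibitem[Nek10]{nekrashevych10}
V.~Nekrashevych, \emph{Free subgroups in groups acting on rooted trees}, Groups Geom. Dyn. \textbf{4} (2010), 847--862.

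\bibitem[Nek14]{nekrashevych14}
V.~Nekrashevych, \emph{Combinatorial models of expanding dynamical systems}, Ergodic Theory Dynam. Systems \textbf{34} (2014), 938--985.

\bibitem[NS18]{nucinkis18}
B.~E.~A. Nucinkis and S.~St.~John-Green, \emph{Quasi-automorphisms of the infinite rooted 2-edge-coloured binary tree}, Groups Geom. Dyn. \textbf{12} (2018), 529--570.

\bibitem[Ols80]{olshanskii80}
A.~Yu. Ol'shanskii, \emph{On the question of the existence of an invariant mean on a group}, Uspekhi Mat. Nauk \textbf{35} (1980), no.~4, 199--200.

\bibitem[OS02]{olshanskii02}
A.~Yu. Ol'shanskii and M.~V. Sapir, \emph{Non-amenable finitely presented torsion-by-cyclic groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{96} (2002), 43--169.

\bibitem[Ope26a]{openai_simple}
OpenAI, \emph{An infinite finitely presented simple amenable group}, preprint, September 2026, \texttt{github.com/openai/math}.

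\bibitem[Ope26b]{openai_F}
OpenAI, \emph{Thompson's group $F$ is nonamenable}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Ope26c]{openai_universal}
OpenAI, \emph{A universal group of type $F_\infty$}, preprint, September 2026, \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
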